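# Borel stabilization and the dimension of $p$-adic orbit spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an action of the $p$-adic integers on a one-dimensional compactum with four-dimensional orbit space. This answers a question of Raymond and Williams from 1960. We also prove that a compact $p$-adic Lie group of dimension $r$ raises cohomological dimension by at most $2r+1$, and that this bound is sharp for every $r\ge1$.

## Table of Contents

1. Introduction
2. Equivariant classes
3. Equivariant perturbation
4. Actions in dimension one
5. Upper bounds
6. Exact values

## 1. Introduction

Dividing a compact space by a profinite group can increase its dimension. This paper concerns the size of the increase. A *compactum* is a compact metrizable space. We write $\dim$ for covering dimension, $\dim_{\mathbb Z}$ for integral cohomological dimension, and $\mathbb Z_p$ for the $p$-adic integers. For a metrizable profinite group $G$, set
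$$
j(G)=\sup\,\bigl(\dim_{\mathbb Z}X/G-\dim_{\mathbb Z}X\bigr).
$$
The supremum is over continuous actions on compacta $X$ with $\dim_{\mathbb Z}X<\infty$. Restricting to free actions defines $j_{\rm free}(G)$.

**The Question of Raymond and Williams**

Yang [19] and Bredon, Raymond and Williams [3] proved that $j(\mathbb Z_p)\le3$. An increase by one goes back to Kolmogorov [8]. Raymond and Williams [13, 14] obtained an increase by two, on spaces of every dimension $n\ge2$. In [13] they raised the question of how large the increase can be, noting that no example with increase three was known. As far as we know, no such example has appeared since, and the bound has not been improved.

We prove that
$$
j(\mathbb Z_p)=3. \tag{1.1}
$$
More precisely, for every prime $p$ and every $n\ge1$, the group $\mathbb Z_p$ acts on an $n$-dimensional compactum whose orbit space has covering and cohomological dimension $n+3$ (Corollary 4.2).

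The construction applies to every nontrivial $G$ of finite strict cohomological dimension $s$. For these groups we obtain
$$
j_{\rm free}(G)=s,\qquad j(G)\ge s+1, \tag{1.2}
$$
with examples in dimension one (Theorem 6.1).

The question arose from work on the Hilbert–Smith conjecture. See [6] for that circle of problems and [11] for a recently announced proof of the conjecture. The conjecture concerns actions on manifolds and does not decide (1.1).

**$p$-adic Lie Groups**

Let $G$ be a compact $p$-adic Lie group of dimension $r$. Iterating the bound for $\mathbb Z_p$ gives $j(G)\le3r$ when $G$ is solvable. It gives no bound for a group such as $SL_2(\mathbb Z_p)$. We prove for all $G$ that
$$
j(G)\le2r+1, \tag{1.3}
$$
with a finer estimate in terms of the Lie algebra (Theorem 5.1). The finer estimate is attained for a family of groups (Theorem 6.2). In particular, for $r\ge1$,
$$
j(\mathbb Z_p^r)=2r+1,\qquad j(SL_2(\mathbb Z_p))=5,\qquad j(GL_2(\mathbb Z_p))=7 .
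$$

**Stabilization and Perturbation**

Our method has a loose parallel in Ye's construction of equivariant Seiberg–Witten Floer homology [20]. There, reducible solutions cannot be removed by an equivariant perturbation. Ye couples the configuration space with a sphere, as in the Borel construction [1], and lets the perturbation depend on the point of the sphere. The resulting family of perturbations is equivariant. He also uses filtration spectral sequences to compare the theories obtained.

We meet a similar difficulty. To make a space one-dimensional, we must extend maps into the circle. Equivalently, we must assign a direction to a complex function $\Phi$ at its zeros. We adjoin this choice as a variable, one for each translate of $\Phi$, so that $G$ acts on the enlarged space. When $G$ is torsion-free, the reduced homology of each new fibre has no higher group cohomology over the stabilizer. A filtration argument then shows that Borel classes of degree one lift to the enlarged space. This gives the increase $s$.

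The additional unit in (1.2) comes from classes of degree two. Their lifting is obstructed, but the obstruction is carried by an invariant *graph*. We therefore work relative to a graph which grows at each step. Maps into the circle always extend over graphs, so the graph does not hinder the next step. It is also invisible to cohomology in degrees at least three.

**Earlier Constructions**

Solving extension problems successively in an inverse sequence is standard in dimension theory, and our torus fibres are relatives of the Edwards–Walsh modification [18, 5]. Equivariant inverse limit constructions appear in [8, 14] and in the work of Dranishnikov and West [7]. Levin [10] studies dimension raising by free $\mathbb Z_p$-actions, and we do not claim the value $j_{\rm free}(\mathbb Z_p)=2$ as new. The spectral sequences in Section 5 are the usual ones of the Borel construction. No analytic result of [20] is used.

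## 2. Equivariant classes

In Sections 2–4, $G$ is a metrizable profinite group and $s\ge2$ is an integer such that
$$
H^i(G;M)=0\quad\text{for all } i>s \text{ and all discrete } G\text{-modules } M. \tag{2.1}
$$
This condition passes to closed subgroups, so $G$ is torsion-free. For $\mathbb Z_p$ one can take $s=2$. We refer to [15, 17] for the cohomology of profinite groups.

A discrete module is *acyclic* if its group cohomology vanishes in positive degrees. We write $C(Z,M)$ for the locally constant functions $Z\to M$, and $C_c(Z,M)$ for those of compact support. Coinduced modules $C(G,M)$ are acyclic.

**Stabilized Chains**

Put $I=C(G,\mathbb Z)$ and $\bar I=I/\mathbb Z$. Splicing the sequences $0\to\bar I^{\otimes i}\to\bar I^{\otimes i}\otimes I\to\bar I^{\otimes(i+1)}\to0$ gives a resolution
$$
0\to\mathbb Z\to J^0\to\cdots\to J^s\to0,\qquad J^i=\bar I^{\otimes i}\otimes I\ \ (i<s),\qquad J^s=\bar I^{\otimes s}.
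$$
It is split as a sequence of abelian groups, and its terms are torsion-free.

For every discrete $M$, the modules $J^i\otimes M$ are acyclic. For $i<s$ they are coinduced. For $i=s$ this follows from (2.1) by dimension shifting. Hence each functor $M\mapsto(J^i\otimes M)^G$ is exact.

**Definition 2.1.** Place $J^i$ in homological degree $-i$. For a chain complex $C$ of discrete $G$-modules, define
$$
H^G_m(C)=H_m\bigl((J\otimes C)^G\bigr).
$$

These groups have long exact sequences and commute with filtered colimits. The finite filtration by the degree in $J$ gives a spectral sequence
$$
H^i(G;H_k(C))\Longrightarrow H^G_{k-i}(C),\qquad 0\le i\le s.
$$
The next lemma is an immediate consequence.

**Lemma 2.2.** *(1) If $H_k(C)=0$ for $m\le k\le m+s$, then $H^G_m(C)=0$.*

*(2) If all $H_k(C)$ are acyclic, or if $H_k(C)=0$ for $k\ne m$, then $H^G_m(C)=H_m(C)^G$.*

A *$G$-polyhedron* is a compact polyhedron on which $G$ acts simplicially through a finite quotient. A *$G$-graph* in it is an invariant subpolyhedron of dimension at most one, possibly empty. For such a pair $(E,\Gamma)$, we define $H^G_m(E,\Gamma)$ using singular chains. If $\Gamma$ is a subcomplex and $m\ge0$, Lemma 2.2(1) shows that
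$$
H^G_m(E^{(m+s)},\Gamma)\longrightarrow H^G_m(E,\Gamma)\quad\text{is onto.} \tag{2.2}
$$

**Pairing with the Orbit Space**

**Definition 2.3.** Let $u\in H^{m+s}(E/G,\Gamma/G;\mathbb Z)$. A representing cocycle defines an equivariant chain map from $C_*(E,\Gamma)$ to the trivial module $\mathbb Z$ placed in degree $m+s$. We denote the induced homomorphism by
$$
\langle u,\cdot\,\rangle:H^G_m(E,\Gamma)\longrightarrow H^s(G;\mathbb Z).
$$

Cohomologous cocycles give equivariantly homotopic chain maps, so the pairing is well defined. It is natural for equivariant maps of pairs. Since $\Gamma/G$ has dimension at most one,
$$
H^{m+s}(E/G,\Gamma/G;\mathbb Z)=H^{m+s}(E/G;\mathbb Z)\qquad(m\ge1). \tag{2.3}
$$
We use this identification throughout.

For a finite quotient $Q$ of $G$, let $F_Q$ be the join of $s+2$ copies of $Q$. It is an $s$-connected free $Q$-polyhedron, and it plays the role of the stabilizing sphere.

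**Lemma 2.4.** *Let $a\in H^s(G;\mathbb Z)$ be inflated from $\bar a\in H^s(Q;\mathbb Z)$. Let $E=S^m\times F_Q$, where $m\ge1$ and $G$ acts trivially on $S^m$. Put*
$$
u=\omega\times\bar a\in H^{m+s}(S^m\times F_Q/Q;\mathbb Z),
$$
*where $\omega$ generates $H^m(S^m;\mathbb Z)$. Then $\langle u,c\rangle=\pm a$ for some $c\in H^G_m(E)$.*

*Proof.* Let $EQ\supset F_Q$ be the infinite join. Its chain complex resolves $\mathbb Z$, so $H^G_0(C_*(EQ))=\mathbb Z$. A cocycle for $\bar a$, viewed as a chain map on this resolution, represents $a\in\operatorname{Ext}^s_G(\mathbb Z,\mathbb Z)$. It therefore sends $1$ to $\pm a$.

By Lemma 2.2(1), the class $1$ comes from some $e\in H_0^G(F_Q)$. Take $c$ to be the cross product of a fundamental cycle of $S^m$ with $e$. ∎

## 3. Equivariant perturbation

This section is devoted to the following result.

**Proposition 3.1.** *Let $E$ be a $G$-polyhedron, $L\subset E$ a closed set, and $\varphi:L\to S^1$ a continuous map. Let $\Gamma\subset E$ be a $G$-graph and $c\in H^G_m(E,\Gamma)$. Assume either that $m=2$, or that $m=1$ and $\Gamma=\emptyset$.*

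*Then there are a $G$-polyhedron $E'$ of dimension at most $m+s$, an equivariant map $q:E'\to E$, a $G$-graph $\Gamma'\subset E'$ and a class $c'\in H^G_m(E',\Gamma')$ such that:*

*(1) $\varphi\circ q$ extends from $q^{-1}(L)$ to $E'$;*

*(2) $\langle q^*u,c'\rangle=\langle u,c\rangle$ for all $u\in H^{m+s}(E/G;\mathbb Z)$;*

*(3) $\Gamma'=\emptyset$ if $m=1$.*

Neither $L$ nor $\varphi$ is assumed invariant. We first prove the algebraic fact that depends on the absence of torsion.

**Lemma 3.2.** *Let a torsion-free metrizable profinite group $K$ act freely on a zero-dimensional compactum $Z$. Then $\Lambda^kC(Z,\mathbb Z)$ is an acyclic $K$-module for every $k\ge1$.*

*Proof.* Let $\operatorname{Conf}_k(Z)\subset Z^k$ be the space of ordered $k$-tuples of distinct points. Consider the map
$$
f_1\wedge\dots\wedge f_k\longmapsto\det\bigl(f_i(z_j)\bigr).
$$
It identifies $\Lambda^kC(Z,\mathbb Z)$ with the alternating functions in $C_c(\operatorname{Conf}_k(Z),\mathbb Z)$. This is clear for finite sets, and it follows for $Z$ by taking the colimit over finite quotients.

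The group $K\times S_k$ acts freely on $\operatorname{Conf}_k(Z)$. Indeed, suppose that $g\in K$ permutes the entries of a configuration. Then $g^{k!}$ fixes a point of $Z$, so $g^{k!}=1$. Hence $g=1$, and the permutation is trivial.

The quotient of $\operatorname{Conf}_k(Z)$ by this action, say $B$, is a countable disjoint union of profinite spaces. A free action of a profinite group on a profinite space admits a continuous section of the orbit map [15, §5.6]. Therefore $\operatorname{Conf}_k(Z)\cong K\times S_k\times B$ equivariantly. The alternating functions thus form the coinduced module $C(K,C_c(B,\mathbb Z))$. ∎

*Proof of Proposition 3.1.* There are four steps.

**Step 1. The enlarged space.**

Since $\dim\Gamma\le1$, the map $\varphi$ extends to a map $L\cup\Gamma\to S^1\subset\mathbb C$. Extend this to a map $E\to\mathbb C$, and approximate it within $1/2$ by a piecewise linear map $\Phi$. Then $\Phi$ has no zero on $L\cup\Gamma$, and $\Phi/|\Phi|$ is homotopic to $\varphi$ on $L$.

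Let $N_0$ be the kernel of the action on $E$. For each open normal subgroup $N$ of $G$ contained in $N_0$, define
$$
\widetilde E_N=\bigl\{(x,\theta)\in E\times(S^1)^{G/N}:\ \Phi(gx)=|\Phi(gx)|\,\theta(g)\ \text{ for all } g\in G\bigr\}. \tag{3.1}
$$
This is a compact semialgebraic set. The finite group $G/N$ acts on it by
$$
h(x,\theta)=\bigl(hx,\ g\mapsto\theta(gh)\bigr),
$$
and the projection $q(x,\theta)=x$ is equivariant.

Over $L$, the function $\theta(1)$ equals $(\Phi/|\Phi|)\circ q$. By the homotopy extension theorem, $\varphi\circ q$ extends over $\widetilde E_N$.

As $N$ decreases, the spaces $\widetilde E_N$ increase. Write $\widetilde E$ for their union. Chains on $\widetilde E$ and on its subspaces will always mean the colimit over $N$ of singular chains. These are complexes of discrete $G$-modules.

For $x\in E$, put
$$
Z_x=\{g\in G:\Phi(gx)=0\}.
$$
This is a union of cosets of $N_0$, and the stabilizer $G_x$ acts freely on it by right translation. Equation (3.1) prescribes $\theta$ off $Z_x$ and leaves it arbitrary on $Z_x$. The fibre $T_x$ of $\widetilde E$ over $x$ is therefore the union of the tori $(S^1)^{Z_x/N}$, and
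$$
H_k(T_x)=\Lambda^kC(Z_x,\mathbb Z) \tag{3.2}
$$
as a $G_x$-module.

Because $\Gamma$ is invariant, $Z_x$ is empty for $x\in\Gamma$. Thus $q$ is a homeomorphism over $\Gamma$, and we regard $\Gamma$ as a subset of every $\widetilde E_N$.

**Step 2. The filtration.**

Triangulate $E$ equivariantly so that $\Gamma$ and $\Phi^{-1}(0)$ are subcomplexes, and so that the stabilizer $G_\sigma$ of each simplex $\sigma$ fixes it pointwise. On the interior of $\sigma$, the set $Z_x$ is a fixed set $Z_\sigma$. The part of $\widetilde E_N$ over this interior is its product with $(S^1)^{Z_\sigma/N}$, compatibly with the action and with changes of $N$.

Let $D$ be the mapping cone of $C_*(\widetilde E)\to C_*(E)$. Let $D_i\subset D$ be the corresponding cone over the $i$-skeleton, with $D_{-1}=0$.

The homology of a compact semialgebraic pair is the Borel–Moore homology of the difference. So (3.2) gives
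$$
H_{i+k+1}(D_i/D_{i-1})=\bigoplus_{\dim\sigma=i}\Lambda^kC(Z_\sigma,\mathbb Z),\qquad k\ge1, \tag{3.3}
$$
and $D_i/D_{i-1}$ has no homology below degree $i+2$.

By Lemma 3.2 for the groups $G_\sigma$, and by Shapiro's lemma, the $G$-modules (3.3) are acyclic. Lemma 2.2(2) now gives
$$
H^G_l(D_i/D_{i-1})=0\qquad\text{for } l<i+2.
$$
The filtration is finite, so
$$
H^G_1(D)=0,\qquad H^G_2(D_0)\longrightarrow H^G_2(D)\ \text{ is onto}. \tag{3.4}
$$
Moreover,
$$
H^G_2(D_0)=\Bigl(\,\bigoplus_{v\in V}C(Z_v,\mathbb Z)\Bigr)^G, \tag{3.5}
$$
where $V$ is the invariant set of vertices $v$ with $Z_v\ne\emptyset$. Note that $V\cap\Gamma=\emptyset$.

**Step 3. Lifting the class.**

Since $q$ is a homeomorphism over $\Gamma$, there is an exact sequence
$$
H^G_m(\widetilde E,\Gamma)\longrightarrow H^G_m(E,\Gamma)\overset{o}{\longrightarrow}H^G_m(D).
$$
If $m=1$, then $c$ lifts by (3.4), and we put $\Gamma'=\emptyset$.

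Suppose that $m=2$. For $v\in V$, take the wedge of the coordinate circles in the torus $(S^1)^{Z_v/N_0}$ over $v$. The union $R$ of these wedges is an invariant graph in $\widetilde E_{N_0}$. Inclusion identifies $H_1(R)$ with the $N_0$-fixed submodule of $\bigoplus_vC(Z_v,\mathbb Z)$. In particular, $H_1(R)^G$ maps onto the group (3.5).

Put $\Gamma'=\Gamma\sqcup R$, and let $D'\subset D$ be the cone of
$$
C_*(\Gamma')\longrightarrow C_*(\Gamma\sqcup V).
$$
Its only homology is $H_1(R)$, in degree two. Hence $H_2^G(D')=H_1(R)^G$. By (3.4), this group maps onto $H^G_2(D)$.

It follows that $o(c)$ vanishes in $H_2^G(D/D')$. But $D/D'$ is the cone of
$$
C_*(\widetilde E,\Gamma')\longrightarrow C_*(E,\Gamma\sqcup V).
$$
Therefore the image of $c$ in $H^G_2(E,\Gamma\sqcup V)$ lifts to $H^G_2(\widetilde E,\Gamma')$.

**Step 4. Return to polyhedra.**

In either case, the lift comes from $H^G_m(\widetilde E_N,\Gamma')$ for some $N$, because $H_m^G$ commutes with filtered colimits.

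A compact semialgebraic set with a semialgebraic action of a finite group has an equivariant triangulation compatible with a given closed invariant semialgebraic subset [12]. Triangulate $(\widetilde E_N,\Gamma')$ in this way, and let $E'$ be the $(m+s)$-skeleton. By (2.2), the lift comes from a class $c'\in H^G_m(E',\Gamma')$.

Property (1) was established in Step 1, and (3) holds by construction. Property (2) follows from naturality of the pairing and from (2.3), since $\Gamma\sqcup V$ is again a graph. ∎

## 4. Actions in dimension one

**Theorem 4.1.** *Assume (2.1) and $H^s(G;\mathbb Z)\ne0$.*

*(1) $G$ acts on a one-dimensional compactum $X$ with*
$$
\dim X/G=\dim_{\mathbb Z}X/G=s+2,\qquad \check H^{s+2}(X/G;\mathbb Z)\ne0 .
$$

*(2) $G$ acts freely on a one-dimensional compactum $X$ with*
$$
\dim X/G=\dim_{\mathbb Z}X/G=s+1 .
$$

*Proof.* Take $m=2$ for (1) and $m=1$ for (2). Fix $0\ne a\in H^s(G;\mathbb Z)$. It is inflated from a finite quotient. Lemma 2.4 provides a $G$-polyhedron $E_0$ and classes $u_0,c_0$ with $\langle u_0,c_0\rangle=\pm a$. Put $\Gamma_0=\emptyset$.

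An *extension problem* on a space is a map from a closed subset to $S^1$. A compact polyhedron has a countable list of extension problems such that every problem is homotopic to a restriction of a listed one. For example, take representatives of all homotopy classes of maps on all subcomplexes of its iterated barycentric subdivisions.

Apply Proposition 3.1 repeatedly to obtain
$$
E_0\longleftarrow E_1\longleftarrow E_2\longleftarrow\cdots,
$$
together with graphs $\Gamma_l$ and classes $c_l\in H^G_m(E_l,\Gamma_l)$. By a diagonal enumeration, arrange that each listed problem on each $E_l$ is solved after pullback to some later stage.

Let $u_l\in H^{m+s}(E_l/G;\mathbb Z)$ be the pullback of $u_0$. For $l\ge1$ we have
$$
\dim E_l\le m+s,\qquad\langle u_l,c_l\rangle=\pm a . \tag{4.1}
$$
In particular, $u_l\ne0$ for every $l$.

For (2) we make one addition. Choose decreasing open normal subgroups $N_l$ with trivial intersection. Before applying Proposition 3.1 to $E_l$, multiply $E_l$ by $F_{G/N_l}$. The cone of the projection from this product has no homology in degrees at most $s+1$. So $c_l$ lifts to the product by Lemma 2.2(1), and (4.1) is preserved. All stabilizers in $E_{l+1}$ then lie in $N_l$.

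Let $X=\varprojlim E_l$. It is a nonempty $G$-compactum, and the action is free in case (2). Since $X/G=\varprojlim E_l/G$, we have $\dim X/G\le m+s$. By continuity of Čech cohomology, the $u_l$ define a nonzero element of $\check H^{m+s}(X/G;\mathbb Z)$. Both dimensions of $X/G$ therefore equal $m+s$.

Now let $A\subset X$ be closed and let $\psi:A\to S^1$ be continuous. The set $A$ is the inverse limit of its projections. Hence $\psi$ is homotopic to the restriction of the pullback of a listed problem on some $E_l$. That problem is solved at a later stage, so $\psi$ extends over $X$. This proves $\dim X\le1$.

Finally, $\dim X\ne0$, because the quotient of a zero-dimensional compactum by a profinite group is zero-dimensional. ∎

**Corollary 4.2.** *For every prime $p$ and every $n\ge1$, there is an action of $\mathbb Z_p$ on a compactum $X_n$ with*
$$
\dim X_n=\dim_{\mathbb Z}X_n=n,\qquad \dim X_n/\mathbb Z_p=\dim_{\mathbb Z}X_n/\mathbb Z_p=n+3 .
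$$

*Proof.* Take $s=2$, and recall that
$$
H^2(\mathbb Z_p;\mathbb Z)=\operatorname{Hom}_{\rm cont}(\mathbb Z_p,\mathbb Q/\mathbb Z)\ne0.
$$
Theorem 4.1(1) gives $X_1$. Put $X_n=X_1\times[0,1]^{n-1}$, with trivial action on the cube. Each interval factor adds one to both dimensions of the space and of its quotient. ∎

## 5. Upper bounds

Let $\mathfrak k$ be a finite-dimensional Lie algebra over $\mathbb Q_p$. Write $\ell(\mathfrak k)$ for the largest length $t$ of a chain
$$
0=\mathfrak k_0\subsetneq\dots\subsetneq\mathfrak k_t=\mathfrak k
$$
of ideals of $\mathfrak k$. Define
$$
\lambda(\mathfrak g)=\max\{\dim\mathfrak k+\ell(\mathfrak k):\ \mathfrak k\subset\mathfrak g\text{ a subalgebra}\}.
$$
Then $\dim\mathfrak g\le\lambda(\mathfrak g)\le2\dim\mathfrak g$. Our aim is the following theorem.

**Theorem 5.1.** *Let $G$ be a compact $p$-adic Lie group with Lie algebra $\mathfrak g$, acting on a compactum $X$. Then*
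$$
\dim_{\mathbb Z/p}X/G\le\dim_{\mathbb Z/p}X+\lambda(\mathfrak g),\qquad
\dim_{\mathbb Z}X/G\le\dim_{\mathbb Z}X+\lambda(\mathfrak g)+1 .
$$

**Sheaves on the Orbit Space**

For a locally compact separable metrizable space $Y$, the dimension $\dim_AY$ is the supremum of the $i$ such that $H^i_c(U;A)\ne0$ for some open $U\subset Y$. We use the following standard facts [2, 5].

- $\dim_AY\le\dim_{\mathbb Z}Y$, and $\dim_A$ does not increase on passing to a locally closed subset.
- If $Y$ is a countable union of closed sets with $\dim_A\le d$, then $\dim_AY\le d$.
- If a compactum $Y$ maps to a zero-dimensional compactum, and all fibres have $\dim_A\le d$, then $\dim_AY\le d$. This follows from the Leray spectral sequence.

A finite group cannot raise $\dim_A$. Indeed, the orbit map is locally injective on each of the locally closed sets where the stabilizer is constant. So the quotient is a countable union of compact sets that embed in the original space.

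**Lemma 5.2.** *Let $\mathcal F$ be a sheaf of $\mathbb Z/p$-vector spaces on a compactum $Y$. Suppose that its stalks vanish outside a countable union of closed sets with $\dim_{\mathbb Z/p}\le d$. Then $H^i_c(U;\mathcal F)=0$ for all open $U$ and all $i>d$.*

*Proof.* Compactly supported cohomology commutes with filtered colimits. We may therefore assume that $\mathcal F$ is generated by finitely many local sections. Filtering by these sections reduces the claim to the case of one section.

In that case $\mathcal F$ is the constant sheaf on a locally closed set $S$, extended by zero. The countable sum theorem gives $\dim_{\mathbb Z/p}S\le d$. ∎

**Lemma 5.3.** *Let a metrizable profinite group $G$ act on a compactum $X$, with orbit map $\pi$, and let $A$ be an abelian group. There are sheaves $\mathcal H^b$ on $X/G$, with $\mathcal H^0=A$ and with stalk $H^b(G_x;A)$ at $\pi(x)$. For every open $U\subset X/G$, there are two first quadrant spectral sequences with a common abutment and with*
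$$
{}'E_2^{a,b}=H^a\bigl(G;H^b_c(\pi^{-1}U;A)\bigr),\qquad {}''E_2^{a,b}=H^a_c(U;\mathcal H^b).
$$

*Proof.* Use the simplicial Borel construction, whose space of $i$-simplices is $G^i\times X$. Push the constant sheaves forward along the maps $G^i\times X\to X/G$. This gives a cochain complex of sheaves $\mathcal C^\bullet$. Let $\mathcal H^b$ be its cohomology sheaves.

The stalk of $\mathcal C^\bullet$ at $\pi(x)$ is the complex of continuous cochains of $G$ with values in $C(G/G_x,A)$. Shapiro's lemma identifies its cohomology with $H^*(G_x;A)$. In particular, $A\to\mathcal H^0$ is an isomorphism.

The maps $G^i\times X\to X/G$ are proper with zero-dimensional fibres. Hence
$$
H^b_c(U;\mathcal C^i)=H_c^b(G^i\times\pi^{-1}U;A)=C\bigl(G^i,H^b_c(\pi^{-1}U;A)\bigr).
$$
The two hypercohomology spectral sequences of $\mathcal C^\bullet$ have the stated form. ∎

**The Isotropy Filtration**

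We recall what is needed about a compact $p$-adic Lie group of dimension $r$ [4, 9, 16]. It has an open normal uniform pro-$p$ subgroup, which is torsion-free. For a uniform group $G$, the logarithm identifies $G$ with a Lie lattice $\mathcal L\subset\mathfrak g$. For each subalgebra $\mathfrak h\subset\mathfrak g$ and each $e\ge0$, the set
$$
H(\mathfrak h,e)=\exp\bigl(p^e(\mathfrak h\cap\mathcal L)\bigr)
$$
is a closed subgroup with Lie algebra $\mathfrak h$. Every closed subgroup with this Lie algebra contains $H(\mathfrak h,e)$ for large $e$. By the theorems of Lazard and Serre, each closed subgroup $K\subset G$ has $p$-cohomological dimension $\dim K$.

If $\mathfrak h\ne0$ is a subalgebra with normalizer $\mathfrak n$, then
$$
\dim\mathfrak h+1+\lambda(\mathfrak n/\mathfrak h)\le\lambda(\mathfrak g). \tag{5.1}
$$
To see this, take the preimage in $\mathfrak n$ of a subalgebra of $\mathfrak n/\mathfrak h$ and of a chain of its ideals. Then prefix the step $0\subsetneq\mathfrak h$.

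*Proof of Theorem 5.1.* Finite groups do not raise dimension, so we may assume that $G$ is uniform. We prove the first inequality by induction on $r=\dim G$, the case $r=0$ being trivial. Write $k=\mathbb Z/p$, $n=\dim_kX$ and $\lambda=\lambda(\mathfrak g)$. We may assume that $n<\infty$.

**Step 1. Orbits with infinite stabilizer.**

For $1\le b\le r$, let $S_b$ be the space of $b$-dimensional subalgebras of $\mathfrak g$. It is closed in a $p$-adic Grassmannian, hence compact and zero-dimensional. Put
$$
P_{b,e}=\{(x,\mathfrak h)\in X\times S_b:\ H(\mathfrak h,e)\subset G_x\}.
$$
The lattices $\mathfrak h\cap\mathcal L$ locally have bases that vary continuously with $\mathfrak h$. So $P_{b,e}$ is closed. It is also invariant under the diagonal action.

Let $X_{b,e}$ be the projection of $P_{b,e}$ to $X$. The compact sets $X_{b',e}/G$ with $b'\ge b$ and $e\ge0$ cover all orbits with $\dim G_x\ge b$. We claim that
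$$
\dim_kX_{b,e}/G\le n+\lambda-b-1 . \tag{5.2}
$$

Consider first the map $P_{b,e}/G\to S_b/G$. Its fibre over the orbit of $\mathfrak h$ is $X^H/N$, where $H=H(\mathfrak h,e)$ and $N$ is the stabilizer of $\mathfrak h$. The group $N$ contains and normalizes $H$. The quotient $N/H$ has Lie algebra $\mathfrak n/\mathfrak h$, of dimension less than $r$.

The induction hypothesis and (5.1) bound the dimension of each fibre. Since $S_b/G$ is zero-dimensional, we obtain
$$
\dim_kP_{b,e}/G\le n+\lambda-b-1 . \tag{5.3}
$$

We now prove (5.2) by descending induction on $b$. The projection $f:P_{b,e}/G\to X_{b,e}/G$ is onto and has zero-dimensional fibres. Over an orbit with $\dim G_x=b$, its fibre is a single point, because $\mathfrak h$ must be the Lie algebra of $G_x$. Thus there is an exact sequence
$$
0\longrightarrow k\longrightarrow f_*k\longrightarrow\mathcal Q\longrightarrow0
$$
in which the stalks of $\mathcal Q$ vanish unless $\dim G_x\ge b+1$.

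If $b=r$, then $\mathcal Q=0$. Otherwise, the descending induction and Lemma 5.2 give
$$
H^i_c(U;\mathcal Q)=0\qquad\text{for } i>n+\lambda-b-2.
$$
Also $H^i_c(U;f_*k)=H^i_c(f^{-1}U;k)$, and this is controlled by (5.3). The long exact sequence proves (5.2).

**Step 2. The whole orbit space.**

Apply Lemma 5.3 with $A=k$. The first spectral sequence shows that the abutment vanishes above degree $n+r$.

For $b\ge1$, the stalks of $\mathcal H^b$ vanish unless $\dim G_x\ge b$. By (5.2) and Lemma 5.2,
$$
{}''E_2^{a,b}=0\qquad\text{if } b\ge1 \text{ and } a+b\ge n+\lambda .
$$
Let $a>n+\lambda$. No nonzero differential can reach ${}''E_2^{a,0}=H^a_c(U;k)$, so this group injects into the abutment. Since $\lambda\ge r$, it is zero. This proves the first inequality.

**Step 3. Integral coefficients.**

Now let $n=\dim_{\mathbb Z}X$. Pro-$p$ groups have no higher cohomology with coefficients in discrete $\mathbb Z[1/p]$-modules. Lemma 5.3 therefore gives
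$$
H^i_c(U;\mathbb Z[1/p])=H^i_c(\pi^{-1}U;\mathbb Z[1/p])^G .
$$
Hence $H^i_c(U;\mathbb Z)$ is a $p$-primary torsion group for $i>n$.

If this group is nonzero, it has an element of order $p$. The Bockstein sequence then gives $H^{i-1}_c(U;\mathbb Z/p)\ne0$. By the first inequality, $i\le n+\lambda+1$. ∎

## 6. Exact values

The strict cohomological dimension of a profinite group is the least $s$ for which (2.1) holds. It is at least two for every nontrivial group, since some open subgroup $U$ has
$$
H^2(U;\mathbb Z)=\operatorname{Hom}_{\rm cont}(U,\mathbb Q/\mathbb Z)\ne0.
$$

If an open subgroup $U\subset G$ acts on $X$, then $G\times_UX$ is a finite disjoint union of copies of $X$, with orbit space $X/U$. The induced action is free if the original one is. Examples for open subgroups therefore give examples for $G$.

**Theorem 6.1.** *Let $G$ be a nontrivial metrizable profinite group of finite strict cohomological dimension $s$. Then $j_{\rm free}(G)=s$ and $j(G)\ge s+1$.*

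*Proof.* For a free action, the sheaves $\mathcal H^b$ of Lemma 5.3 vanish for $b>0$. Taking $A=\mathbb Z$ gives $j_{\rm free}(G)\le s$.

Choose a discrete module $M$ with $H^s(G;M)\ne0$. It is a quotient of a direct sum of modules $\mathbb Z[G/U]$ with $U$ open. The functor $H^s(G;\cdot)$ is right exact and commutes with direct sums. By Shapiro's lemma, $H^s(U;\mathbb Z)\ne0$ for some open $U$. Both lower bounds follow from Theorem 4.1, applied to $U$. ∎

A Lie algebra is *unimodular* if $\operatorname{tr}\operatorname{ad}\xi=0$ for all its elements $\xi$.

**Theorem 6.2.** *Let $G$ be a compact $p$-adic Lie group of dimension $r\ge1$. Suppose that $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_t$, where the $\mathfrak g_i$ are nonzero unimodular ideals. Then*
$$
j(G)\ge r+t+1 .
$$
*Equality holds if each $\mathfrak g_i$ is either one-dimensional or simple of dimension three.*

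*Proof.* Pass to an open subgroup $G_1\times\dots\times G_t$, where $G_i$ is uniform with Lie algebra $\mathfrak g_i$ of dimension $r_i$.

By Lazard [9, V.2.5.8], $G_i$ is a Poincaré duality group of dimension $r_i$ whose dualizing character is given by $\det\operatorname{Ad}$. This character is trivial here. Consequently
$$
H^{r_i}(G_i;\mathbb Z/p)=\mathbb Z/p\quad\text{injects into}\quad H^{r_i}(G_i;\mathbb Q/\mathbb Z)=H^{r_i+1}(G_i;\mathbb Z).
$$
In other words, a generator $b_i$ has nonzero integral Bockstein $\beta b_i$. Moreover, (2.1) holds for $G_i$ with $s=r_i+1$ [17, I.3.2].

Carry out the proof of Theorem 4.1(1) for $G_i$, with $a=\beta b_i$. In Lemma 2.4, choose $\bar a=\beta\bar b_i$, where $b_i$ is inflated from $\bar b_i$. We obtain a one-dimensional $G_i$-compactum $X_i$ whose orbit space is an inverse limit of polyhedra $Y_{i,l}$. The pullbacks of $\omega\times\bar b_i$ are compatible classes
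$$
v_{i,l}\in H^{r_i+2}(Y_{i,l};\mathbb Z/p),\qquad\beta v_{i,l}\ne0 .
$$

On a compact polyhedron, a class mod $p$ lifts to an integral class exactly when it vanishes on all torsion classes in integral homology. This follows from the universal coefficient theorem. So $v_{i,l}$ is nonzero on some torsion class $y_{i,l}$.

The product $v_{1,l}\times\dots\times v_{t,l}$ is then nonzero on the torsion class $y_{1,l}\times\dots\times y_{t,l}$. Its Bockstein is therefore nonzero for every $l$. Passing to the limit gives
$$
\check H^{\,r+2t+1}\Bigl(\prod_iX_i/G_i;\ \mathbb Z\Bigr)\ne0 .
$$
Since $\dim\prod_iX_i\le t$, the lower bound follows.

For the equality, we first note that $\lambda$ is subadditive under direct sums. Indeed, let $\mathfrak k\subset\mathfrak g'\oplus\mathfrak g''$ be a subalgebra. Its dimension is the sum of the dimensions of $\mathfrak k\cap\mathfrak g'$ and of its image in $\mathfrak g''$. Each step in a chain of ideals of $\mathfrak k$ enlarges either the intersection with $\mathfrak g'$ or the image in $\mathfrak g''$.

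A one-dimensional algebra has $\lambda=2$. A three-dimensional simple algebra has $\lambda=4$, since it contributes $3+1$ and its proper subalgebras contribute at most $2+2$. Under the stated hypothesis, therefore, $\lambda(\mathfrak g)\le r+t$. Theorem 5.1 gives $j(G)\le r+t+1$. ∎

The groups $\mathbb Z_p^r$, $SL_2(\mathbb Z_p)$ and $GL_2(\mathbb Z_p)$ have $t=r$, $t=1$ and $t=2$, respectively. This gives the values stated in the introduction, and shows that (1.3) is sharp in every positive dimension.

**Remark 6.3.** We do not determine $j(G)$ for every compact $p$-adic Lie group. For the three-dimensional Heisenberg group, our results give only $5\le j(G)\le7$.
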